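\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\eps{\epsilon}
\def\al{\alpha}
\def\pr{\partial}
\def\nb{\nabla}
\def\la{\langle}
\def\ra{\rangle}
\def\les{\lesssim}
\def\lm{\lambda}
\def\ee{\mathsf{e}}
\def\sY{\mathsf{Y}}
\def\sz{\mathsf{z}}
\def\sn{\mathsf{n}}
\def\cZ{\mathcal{Z}}
\def\cS{\mathcal{S}}
\allowdisplaybreaks

\begin{document}
\title[Landau damping above the threshold]{Landau damping above the stability threshold: the sharp lifetime of waves for the Vlasov-Poisson-Fokker-Planck equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how strong and how long-lived the electric field of a weakly collisional plasma can be when the perturbation exceeds the stability threshold. For the Vlasov-Poisson-Fokker-Planck equations on $\T^n\times\R^n$, $n\le3$, with collision frequency $\nu$, we prove that an initial free energy at most $\eps^2$ implies
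\[
\int_0^T\|E\|_{L^1}^2\,dt\les\eps^2+\eps^{8/3}\min\{T,\eps^{4/3}\nu^{-1}\},\qquad T\le\nu^{-1},
\]
and that the spatial inhomogeneity has an averaged lifetime $O(\nu^{-1/3}+\eps^{4/3}\nu^{-1})$. No smallness and no bound on derivatives is assumed. Both estimates are optimal, up to an arbitrarily small power of $\nu$, at every size $\eps=\nu^a$ with $0\le a<\frac12$. To show this we construct nonlinear travelling waves and prove their stability far beyond the enhanced dissipation time $\nu^{-1/3}$. In particular, small $\nu$-independent bounds in $H^s$, $s<\frac32$, allow a field that stays undamped until time $\nu^{-1+\delta}$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns electrons on $\T^n_x\times\R^n_v$, $n=1,2,3$, which move in a fixed neutralizing background and collide with a heat bath at frequency $\nu$. Their distribution $F\ge0$ obeys the Vlasov-Poisson-Fokker-Planck (VPFP) equations
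\begin{equation}\label{VPFP}
\begin{cases}
\pr_tF+v\cdot\nb_xF+E\cdot\nb_vF=\nu\nb_v\cdot(\nb_vF+vF),\\[1mm]
E=\nb_x\Delta_x^{-1}P_{\ne}\displaystyle\int_{\R^n}F\,dv,\qquad F(0)=F_{\rm in}.
\end{cases}
\end{equation}
The torus has period $2\pi$, its measure is normalized to one, and $P_{\ne}$ removes the spatial mean. We call a function \emph{smooth} if it is $C^\infty$ and all its derivatives decrease rapidly in velocity, locally uniformly in time.

The equilibrium of unit mass is $\mu(v)=(2\pi)^{-n/2}e^{-|v|^2/2}$. We measure the distance to it by the free energy
\[
\mathcal F(F)=\iint\Big(F\log\frac F\mu-F+\mu\Big)dx\,dv+\frac12\int|E|^2dx .
\]
Smooth solutions satisfy the classical identity
\begin{equation}\label{H}
\mathcal F(F(t))+\nu\int_0^tI\,dt'=\mathcal F(F_{\rm in}),\qquad I=\iint F\Big|\nb_v\log\frac F\mu\Big|^2dx\,dv.
\end{equation}

Two effects drive small perturbations to equilibrium. The first is \textbf{Landau damping}, the decay of $E$ by phase mixing, which was proved for $\nu=0$ and analytic or Gevrey data in \cite{MV,BMM}. The second is \textbf{enhanced dissipation}: mixing and collisions together remove the $x$-dependence of $F$ in a time $\nu^{-1/3}$ instead of $\nu^{-1}$. Both hold for perturbations of size $\nu^{1/3}$ in high Sobolev spaces \cite{B17,CLN}, and for larger ones in Gevrey classes \cite{BZZ,Luo24}. Bedrossian \cite{B22} asked for the sharp threshold at very low regularity. Zhao and Zi \cite{ZZ} proved stability at size $\nu^{1/2}$ in a weighted $L^2$ space (with a logarithmic $x$-derivative if $n=3$), and found slightly larger data which grow transiently.

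The instability results that we know of all concern times $t\les\nu^{-1/3}$. This is the case in \cite{ZZ}, and for the recent echo cascades of Zhao and Zi \cite{ZZ2} and Luo \cite{Luo26}. The solutions of \cite{Luo26} still relax at the enhanced rate afterwards. These results show that uniform estimates break down, but they leave the following question open.

\smallskip
\emph{Above the threshold, does the plasma really take longer than $\nu^{-1/3}$ to become homogeneous? If so, how long, and how much electric field survives in the meantime?}
\smallskip

We answer it for data measured by the free energy. Such data need not be bounded in $L^2$, so, in the spirit of \cite{BGL}, we use the renormalized fluctuation
\begin{equation}\label{defq}
q=2\mu\,\frac{F-\mu}{F+\mu}.
\end{equation}
It agrees with $F-\mu$ to first order, it is independent of $x$ exactly when $F$ is, and $\|q\|_{L^2}^2\les\mathcal F(F)$. The first theorem holds at all amplitudes.

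\begin{thm}\label{thm1}
Let $n\le3$, $1\le p<\frac32$, $0\le\nu\le1$ and $\eps>0$. Let $F\ge0$ be a smooth solution of \eqref{VPFP} of unit mass on $[0,T]$, where $\nu T\le1$, and suppose that $\mathcal F(F_{\rm in})\le\eps^2$. Then, with $C$ depending only on $p$, we have
\begin{itemize}
\item a space-time Landau damping estimate
\begin{equation}\label{LD}
\int_0^T\|E(t)\|_{L^p}^2\,dt\le C\eps^2+C\eps^{8/3}\min\Big\{T,\frac{\eps^{4/3}}{\nu}\Big\};
\end{equation}
\item for $\nu>0$, a bound on the lifetime of the inhomogeneity
\begin{equation}\label{ED}
\int_0^T\|P_{\ne}q(t)\|_{H^{-2}_xL^2_v}^2\,dt\le C\eps^2\Big(\nu^{-1/3}+\frac{\eps^{4/3}}{\nu}\Big).
\end{equation}
\end{itemize}
\end{thm}

For $\eps\le\nu^{1/2}$ these are the bounds of the linear theory. For $\eps\gg\nu^{1/2}$ they leave room for a field of amplitude $\eps^{4/3}$ that lasts for a time $\eps^{4/3}/\nu$. The second theorem, applied with $\gamma\approx\eps^{2/3}$, shows that this occurs.

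\begin{thm}\label{thm2}
Let $n=1$. There is $\gamma_0\in(0,1)$ such that for every $\delta\in(0,\frac14)$ there are $\nu_0,C>0$ with the following property. If
\[
0<\nu\le\nu_0,\qquad \nu^{1-4\delta}\le\gamma^3\le\gamma_0^3,
\]
then there is a smooth datum $F_{\rm in}\ge\mu/2$ of unit mass with
\begin{equation}\label{size}
\mathcal F(F_{\rm in})\le C\gamma^3,\qquad\|\la v\ra^m(F_{\rm in}-\mu)\|_{H^s_{x,v}}\le C_{m,\delta}\,\gamma^{\frac32-s}\quad(m\ge0,\ 0\le s\le\tfrac32),
\end{equation}
and a phase $\xi(t)$, such that for all $0\le t\le\nu^{2\delta}\gamma^2/\nu$ the solution satisfies
\begin{equation}\label{wave}
\big\|E(t)-\nu^\delta\gamma^2\sin(x-\xi(t))\big\|_{L^\infty}\le C\nu^{2\delta}\gamma^2,\qquad
\|P_{\ne}q(t)\|_{H^{-2}_xL^2_v}\ge C^{-1}\nu^\delta\gamma^{3/2}.
\end{equation}
The same bounds hold for every smooth nonnegative datum within distance $\nu^{11}$ of $F_{\rm in}$ in $L^1\cap L^2$.
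\end{thm}

Multiplying this solution by a Maxwellian in $(v_2,\dots,v_n)$ gives solutions for $n=2,3$. The two theorems then identify the exact exponents.

\begin{coro}\label{coro}
Let $n\le3$, $0\le a<\frac12$ and $\eps=\nu^a$. Take suprema over the smooth nonnegative solutions on $[0,\nu^{-1}]$ of unit mass with $\mathcal F(F_{\rm in})\le\eps^2$. As $\nu\to0$,
\[
\sup\int_0^{1/\nu}\|E\|_{L^1}^2dt=\eps^4\nu^{-1+o(1)},\qquad
\sup\frac1{\eps^2}\int_0^{1/\nu}\|P_{\ne}q\|_{H^{-2}_xL^2_v}^2dt=\eps^{4/3}\nu^{-1+o(1)}.
\]
\end{coro}

\begin{rem}
We compare the results with earlier work.
\begin{itemize}
\item \emph{Just above the threshold.} Take $\gamma=\nu^{\frac13-\eps_0}$, which gives the size $\nu^{\frac12-\frac32\eps_0}$ used in \cite{ZZ}. There, growth is obtained at a time $\ll\nu^{-1/3}$. Here, the field does not decay at all until time $\nu^{-\frac13-2\eps_0+2\delta}\gg\nu^{-1/3}$.
\item \emph{Data independent of $\nu$.} Take $\gamma$ small and fixed. Every $\nu$-independent weighted $H^s$ ball around $\mu$, $s<\frac32$, then contains waves that are undamped until time $\nu^{-1+\delta}$, for any $\delta>0$ and all small $\nu$.
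\item \emph{No collisions.} Lin and Zeng \cite{LZ} found exact BGK waves \cite{BGK} in these balls when $\nu=0$. For their linear stability theory see \cite{GL,BGHP,W} and the references there. Estimate \eqref{LD} with $\nu=0$ shows that every solution of the Vlasov-Poisson equation damps, in time average, down to the level $\eps^{4/3}$.
\end{itemize}
\end{rem}

\begin{rem}
Theorem \ref{thm1} is integrated in time, and it does not exclude short late bursts. Its class of data contains the nonnegative part of a ball of $L^2(\mu^{-1}dx\,dv)$, but it is not comparable with the polynomially weighted ball of \cite{ZZ}. We do not know whether the factors $\nu^\delta$ in Theorem \ref{thm2} can be removed.
\end{rem}

\subsection{Notation}
We write $f_k$ for the Fourier coefficients in the periodic variable, $P_0f$ for the mean, and $\hat f_k(\eta)=\int e^{-i\eta\cdot v}f_k\,dv$. In a mixed norm such as $L^2L^2$ or $L^\infty H^{-2}$ the first exponent refers to time. The symbol $X\les Y$ means $X\le CY$ with $C$ independent of $\nu,\eps,\gamma,k$ and time. In Sections \ref{sec4} and \ref{sec5} the constant may depend on $\delta$. We often use that a bounded holomorphic function on $\{\operatorname{Re}\lm>0\}$, acting on Laplace transforms, defines a causal operator on $L^2(0,T)$ whose norm is at most its supremum.

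\section{Main idea}
The exponents come from one scaling. A feature of width and height $\gamma$ in the velocity distribution costs a free energy $\eps^2=\gamma^3$ and changes the dielectric function by $O(1)$; this is the scaling of \cite{LZ,ZZ}. Such a feature can carry a field of size $\gamma^2=\eps^{4/3}$, and collisions erase it in a time $\gamma^2/\nu$.

\subsection{Artificial collisions}
The nonlinear term is a velocity divergence. As in \cite{ZZ}, a diffusion of strength $\nu_*$ controls its effect on the density in $L^2_t$, provided that $\eps^2\ll\nu_*$. The physical diffusion is too weak above the threshold. We therefore add a diffusion of strength $\nu_*\approx\nu+\eps^2$ to both sides of the equation, a device familiar from velocity averaging \cite{PS,Bou}. The new source is paid for by the entropy dissipation \eqref{H}, and its cost is the second term in \eqref{LD} and \eqref{ED}. No energy estimate other than \eqref{H} is needed.

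\subsection{A wave in a plateau}
It is known in plasma physics that a plateau in the distribution can support undamped waves \cite{HD,Val}, and that collisions damp such waves by restoring the slope \cite{ZK}. We design a plateau with exactly one neutral mode, at $k=\pm1$. The particles trapped by the wave lie inside the plateau, where $F$ is constant, so the separatrix plays no role. A parity argument gives a slowly varying nonlinear wave that solves \eqref{VPFP} up to any power of $\nu$. The use of such high-order approximations goes back to Grenier \cite{Gr}.

\subsection{Stability of the wave}
The main difficulty is to bound the linearized flow around the wave by a fixed power of $\nu^{-1}$ over the whole lifetime. The field of the wave is too strong to be treated perturbatively, so we remove it by angle-frequency coordinates. Collisions then have variable coefficients and mix the angle modes. We handle this with a multiplier of ghost type (compare \cite{Al,B17}) which gains one angle derivative, so that no commutator estimate is required. The neutral mode has two real components. Its phase is modulated, and its amplitude is controlled by conservation of momentum.

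\section{Damping estimates}
In this section we prove Theorem \ref{thm1}.

\subsection{Reformulation}
Let $h=F/\mu$ and $b=2(h-1)/(h+1)$, so that $q=\mu b$. As a function of $h\ge0$, $b$ satisfies $|b|\le2$, $hb'=1-b^2/4$, $(b')^2+|b''|\les h^{-1}$ and
\[
b^2\les h-1-b=\frac{(h-1)^2}{h+1}\les h\log h-h+1 .
\]
Since $\pr_th+v\cdot\nb_xh+E\cdot(\nb_vh-vh)=\nu\mu^{-1}\nb_v\cdot(\mu\nb_vh)$, the chain rule gives
\begin{equation}\label{eqq}
\pr_tq+v\cdot\nb_xq-E\cdot v\mu=\nu\nb_v\cdot(\mu\nb_vb)+\mathfrak m+N[E].
\end{equation}
Here $\mathfrak m=-\nu\mu b''|\nb_vh|^2$, and the nonlinear term has the two forms
\begin{equation}\label{twoforms}
N[E]=-E\cdot\big(\mu\nb_vb+\tfrac14v\mu b^2\big)=-\nb_v\cdot(Eq)-E\cdot v\mu\big(b+\tfrac14b^2\big).
\end{equation}
By \eqref{H}, for each fixed $j$,
\begin{equation}\label{apriori}
\|\la v\ra^jq\|_{L^2}\les\eps,\qquad\|\la v\ra^j\mu\nb_vb\|_{L^2}^2\les I,\qquad\|\mathfrak m\|_{L^1L^1}\les\nu\int_0^TI\,dt\le\eps^2 .
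\end{equation}
Split the density as $\int(F-\mu)dv=\rho^q+\rho^{\rm r}$, where $\rho^q=\int q\,dv$. Then $\|\rho^q\|_{L^2}\les\eps$ and $\|\rho^{\rm r}\|_{L^1}\les\eps^2$.

Let $E^{\rm lo}$ be the field generated by the modes $0<|k|\le\eps^{-1}$ of $\rho^q$, and let $\tilde E=E-E^{\rm lo}$. The remaining modes of $\rho^q$ generate a field that is $O(\eps^2)$ in $L^2$. The kernel of $\nb\Delta^{-1}$ is $O(|x|^{1-n})$, so it lies in weak $L^{3/2}$. Therefore, at each time,
\begin{equation}\label{weak}
|\{|\tilde E|>s\}|\les(\eps^2/s)^{3/2}\quad(s>0),\qquad\|\tilde E\|_{L^p}\les\eps^2\quad(p<\tfrac32).
\end{equation}

\subsection{A linear estimate}
For $0<\nu_*\le2$ put $\lm_k=\nu_*^{1/3}|k|^{2/3}$, and write $\|f\|_*=\|\la v\ra^2f\|_{L^2_v}$.

\begin{lem}\label{lemlin}
Let $k\ne0$, $\rho_k^q=\int q_k\,dv$ and $E_k=-ik|k|^{-2}(\rho^q_k+\rho^{\rm r}_k)$. Suppose that on $[0,T]$
\begin{equation}\label{art}
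\pr_tq_k+ik\cdot v\,q_k-\nu_*\Delta_vq_k-E_k\cdot v\mu=S_k+\nb_v\cdot G_k+\Delta_vH_k+\mathfrak m_k,
\end{equation}
and set
\[
\mathsf R_k^2=\|q_k(0)\|_*^2+\int_0^T\big(\lm_k^{-1}\|S_k\|_*^2+\nu_*^{-1}\|G_k\|_*^2+\lm_k\nu_*^{-2}\|H_k\|_*^2\big)dt .
\]
Then
\begin{equation}\label{lin1}
\|\rho_k^q\|_{L^2_t}^2\les|k|^{-1}\mathsf R_k^2+\lm_k^{-1}\|\mathfrak m_k\|_{L^1L^1}^2+|k|^{-4}\|\rho_k^{\rm r}\|_{L^2_t}^2 .
\end{equation}
If $H_k=0$, then also
\begin{equation}\label{lin2}
\lm_k\|q_k\|_{L^2L^2}^2\les\mathsf R_k^2+\nu_*\|\nb_vq_k\|_{L^2L^2}^2+|k|^{-1}\|E_k\|_{L^2_t}^2+|k|\nu_*^{-1}\|\mathfrak m_k\|_{L^1L^1}^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\Sigma$ be $E_k\cdot v\mu$ plus the right side of \eqref{art}. Then
\begin{equation}\label{Duh}
\hat q_k(t,\eta)=\Gamma(t,\eta)\hat q_k(0,\eta+kt)+\int_0^t\Gamma(s,\eta)\hat\Sigma(t-s,\eta+ks)\,ds,
\end{equation}
where $\Gamma(t,\eta)=\exp(-\nu_*\int_0^t|\eta+ks|^2ds)\le e^{-\lm_k^3t^3/12}$. Integrating over $s>0$,
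\begin{equation}\label{Gam}
\int\Gamma^2ds\les\frac1{\lm_k},\qquad\int\Gamma^2|\eta+ks|^2ds\le\frac1{2\nu_*},\qquad\int\Gamma(s,0)^2|ks|^4ds\les\frac{\lm_k}{\nu_*^2}.
\end{equation}

At $\eta=0$, \eqref{Duh} is a Volterra equation
\[
\rho_k^q+K_k*(\rho^q_k+\rho_k^{\rm r})=\Phi_k,\qquad K_k(t)=te^{-|k|^2t^2/2-\nu_*|k|^2t^3/3}.
\]
The trace theorem gives $\int_\R|\hat f(ks)|^2ds\les|k|^{-1}\|f\|_*^2$. We apply the Cauchy-Schwarz inequality in $s$ and \eqref{Gam} to $S_k,G_k,H_k$, and Young's inequality to $\mathfrak m_k$. This bounds $\|\Phi_k\|_{L^2_t}^2$ by the first two terms on the right of \eqref{lin1}.

Next, $\|K_k\|_{L^1}\le|k|^{-2}$. On $\operatorname{Re}\lm\ge0$ the Laplace transform of $K_k$ therefore has modulus less than $1$, except in the limiting case $|k|=1$, $\nu_*=0$, $\lm=0$, where it equals $+1$. It tends to zero at infinity, uniformly in $\nu_*$. By compactness it stays a fixed distance from $-1$. This proves \eqref{lin1}.

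For \eqref{lin2} let $\eta_k=(|k|/\nu_*)^{1/3}$, so that $\eta_k^2=\lm_k/\nu_*$ and $\eta_k/|k|=\lm_k^{-1}$. The region $|\eta|>\eta_k$ is controlled by the term $\nu_*\|\nb_vq_k\|_{L^2L^2}^2$. For $|\eta|\le\eta_k$ we estimate \eqref{Duh} in $L^2_t$ as above, and use
\[
\int_{|\eta|\le\eta_k}\int_\R|\hat f(\eta+ks)|^2ds\,d\eta\les\lm_k^{-1}\|f\|_{L^2}^2
\]
for the datum, $S_k$ and $G_k$. The term $E_k\cdot v\mu$ has $L^2_t$ norm $\les|k|^{-1}e^{-|\eta_\perp|^2/4}\|E_k\|_{L^2_t}$, where $\eta_\perp$ is the component of $\eta$ orthogonal to $k$. The term $\mathfrak m_k$ has $L^2_t$ norm $\les\lm_k^{-1/2}\|\mathfrak m_k\|_{L^1L^1}$. We square and integrate in $\eta$, using $\eta_k^n\les|k|/\nu_*$.
\end{proof}

\subsection{Estimates of the field}
Let $A\ge1$ be an absolute constant fixed below. If $\eps>A^{-1/2}$, both \eqref{LD} and \eqref{ED} follow from $\|E\|_{L^2}+\|q\|_{L^2}\les\eps$ and $\nu T\le1$. So we assume $\eps\le A^{-1/2}$ and put
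\[
\nu_*=\nu+A\eps^2,\qquad
\mathsf X^2=\sum_{0<|k|\le1/\eps}|k|^{-3/2}\|\rho_k^q\|_{L^2_t}^2\approx\|E^{\rm lo}\|_{L^2H^{1/4}}^2 .
\]
We subtract $\nu_*\Delta_vq$ from both sides of \eqref{eqq} and apply \eqref{lin1}. The term $\mathfrak m$ contributes at most a multiple of
\[
\eps^4\nu_*^{-1/3}\sum_{0<|k|\le1/\eps}|k|^{-13/6}\les\eps^{\frac{10}3-\frac56}\le\eps^2 .
\]
Hence
\begin{equation}\label{X}
\mathsf X^2\les\sum_{0<|k|\le1/\eps}|k|^{-5/2}\mathsf R_k^2+\eps^2+\eps^4T .
\end{equation}
The datum contributes $O(\eps^2)$ to the sum.

For $N[E^{\rm lo}]$ we use the second form in \eqref{twoforms}, with its two terms placed in $G$ and $S$. For $n\le3$ we have $H^{1/4}\subset L^{12/5}$ and $L^{12/11}\subset H^{-5/4}$, so $H^{1/4}\cdot L^2\subset H^{-5/4}$. We apply this for each $v$ and use $\lm_k\gtrsim\nu_*$. The contribution of $N[E^{\rm lo}]$ to $\sum_{k\ne0}|k|^{-5/2}\mathsf R_k^2$ is then
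\begin{equation}\label{loop}
\les\nu_*^{-1}\eps^2\mathsf X^2\le A^{-1}\mathsf X^2 .
\end{equation}
The constants in \eqref{X} and \eqref{loop} do not depend on $A$, and we fix $A$ so that this term is absorbed. The other sources are distributed in two different ways.

\smallskip\noindent\emph{Case 1: using the dissipation.} Let $\nu>0$ and $\mathsf B^2=\eps^2\nu_*/\nu\approx\eps^2+\eps^4/\nu$. Take $H=0$, and put $\nu\mu\nb_vb-\nu_*\nb_vq$ in $G$. By \eqref{apriori} and $\nu T\le1$, it contributes
\begin{equation}\label{visc}
\les\nu_*\int_0^T(I+\eps^2)\,dt\les\mathsf B^2 .
\end{equation}
Write $\tilde E=E'+E''$, where $E'=\tilde E\,\mathbf 1_{|\tilde E|\le\eps^{-2/3}}$. By \eqref{weak},
\[
\|E'\|_{L^2}\les\eps^{4/3},\qquad\|E''\|_{L^1}\les\eps^{10/3}.
\]
We put $N[E']$, in its first form, in $S$. Each of its Fourier coefficients has $\|\cdot\|_*$ norm $\les\eps^{4/3}(I^{1/2}+\eps)$. It therefore adds to $\mathsf R_k^2$ at most a multiple of
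\begin{equation}\label{Ep}
\lm_k^{-1}\eps^{14/3}\nu^{-1}\le|k|^{-2/3}\eps^4\nu^{-1}.
\end{equation}
For $N[E'']$ we use the second form and $|b|\le2$. It adds to $\mathsf R_k^2$ at most a multiple of
\begin{equation}\label{Epp}
\nu_*^{-1}\eps^{20/3}T\le\eps^{14/3}\nu^{-1}.
\end{equation}
Now $\sum|k|^{-19/6}<\infty$ and $\sum_{|k|\le1/\eps}|k|^{-5/2}\les\eps^{-1/2}$. So \eqref{X} gives
\begin{equation}\label{X1}
\mathsf X^2\les\mathsf B^2\approx\eps^2+\eps^4/\nu .
\end{equation}

\smallskip\noindent\emph{Case 2: without the dissipation.} Let $0\le\nu\le\eps^2$, so that $\nu_*\approx\eps^2$. Take $H=-\nu_*q$. It contributes $\les\nu_*^{1/3}\eps^2T\approx\eps^{8/3}T$ to the sum in \eqref{X}. The term $\nu\mu\nb_vb$ in $G$ contributes $\les\eps^2$.

For $N[\tilde E]$ we use the second form. The function $x\mapsto\|\la v\ra^3q\|_{L^2_v}$ is $O(1)$ in $L^\infty$ and $O(\eps)$ in $L^2$, hence $O(\eps^{3/5})$ in $L^{10/3}$. By \eqref{weak} with $p=\frac{10}7$, the corresponding Fourier coefficients of $G$ and $S$ have $\|\cdot\|_*$ norm $\les\eps^{13/5}$. They contribute $\les\nu_*^{-1}\eps^{-1/2}\eps^{26/5}T\le\eps^{27/10}T$. Thus
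\begin{equation}\label{X2}
\mathsf X^2\les\eps^2+\eps^{8/3}T .
\end{equation}

Finally, $\|E\|_{L^2L^p}^2\les\mathsf X^2+\eps^4T$ by \eqref{weak}. Estimate \eqref{LD} follows from \eqref{X1} if $\nu>\eps^2$, and from \eqref{X1} and \eqref{X2} if $\nu\le\eps^2$.

\subsection{Estimates of the distribution}
We use the sources of Case 1. By \eqref{loop}--\eqref{X1} we have $\sum_{k\ne0}|k|^{-14/3}\mathsf R_k^2\les\mathsf B^2$. Moreover, $\|E_k\|_{L^2_t}\le\|E\|_{L^2L^1}\les\mathsf B$ and $\nu_*^{-1}\|\mathfrak m_k\|_{L^1L^1}^2\les\eps^2$, and $\nu_*\|\nb_vq\|_{L^2L^2}^2$ is bounded as in \eqref{visc}. Multiply \eqref{lin2} by $|k|^{-4}\lm_k^{-1}=\nu_*^{-1/3}|k|^{-14/3}$ and sum over $k\ne0$. Since $\sum|k|^{-11/3}<\infty$,
\[
\int_0^T\|P_{\ne}q\|_{H^{-2}_xL^2_v}^2dt\les\nu_*^{-1/3}\mathsf B^2=\eps^2\,\frac{\nu_*^{2/3}}{\nu}.
\]
This is \eqref{ED}, and Theorem \ref{thm1} is proved. \qed

\section{Construction of the wave}\label{sec4}
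\subsection{Reformulation}
From now on $n=1$, $\nu$ is small in terms of $\delta$, and
\begin{equation}\label{par}
\al=\nu^\delta,\qquad\kappa=\nu\gamma^{-3}\in[\nu,\al^4],\qquad T=\al^2/\kappa\le\nu^{-1},\qquad\gamma\ge\nu^{1/3}.
\end{equation}
For a speed $c(s)$ to be chosen, introduce
\[
s=\gamma\frac{1-e^{-\nu t}}\nu,\qquad y=x-\int_0^sc,\qquad u=\frac{e^{\nu t}v}\gamma,\qquad\beta=e^{\nu t}=(1-\gamma^2\kappa s)^{-1},
\]
and write
\begin{equation}\label{scale}
F=\gamma\beta f(s,y,u),\qquad E=\gamma^2\beta^{-2}\ee[f].
\end{equation}
This removes the friction. The time interval of Theorem \ref{thm2} is mapped into $0\le s\le T$. We write $t$ again for $s$. Then \eqref{VPFP} becomes
\begin{equation}\label{W}
\pr_tf+(u-c)\pr_yf+\ee[f]\pr_uf=\kappa\beta^3\pr_u^2f,\qquad\ee[f]=\beta^2\pr_y^{-1}P_{\ne}\int f\,du,
\end{equation}
where $\pr_y^{-1}$ denotes the primitive of mean zero. On $[0,T]$ we have $\beta=1+O(\al^2)$ and $\dot\beta=O(\kappa)$.

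\subsection{Generation of a neutral eigenvalue}
Fix $\chi\in C_c^\infty(\R;[0,1])$ with $\chi=1$ on $[-5,5]$. For $\sigma\in C_c^\infty(\R)$ with $\int\sigma=0$ and $\sigma'=0$ on $[-5,5]$, and for $M>0$, define
\[
f_0(u)=\gamma^{-1}\big[\mu(\gamma u)+\chi(u)(\bar\mu-\mu(\gamma u))\big]+M\sigma(u),\qquad\bar\mu=\frac{\int\chi(u)\mu(\gamma u)du}{\int\chi\,du}.
\]
Then $\int f_0=\gamma^{-2}$, which corresponds to unit mass, and $f_0$ is constant on $[-5,5]$. Its derivative is
\begin{equation}\label{w}
w:=f_0'=\mu'(\gamma u)+M\sigma'(u)+\gamma\sigma_\gamma(u),
\end{equation}
where $\sigma_\gamma$ is bounded in $C_c^\infty$ uniformly in $\gamma$. For $\operatorname{Im}z>0$, and by continuity for $\operatorname{Im}z=0$, let $\mathcal C[w](z)=\int w(u)(u-z)^{-1}du$.

\begin{lem}\label{lemP}
There exist $\sigma$ as above, constants $\gamma_0,c_0>0$ and, for each $\gamma\le\gamma_0$, a number $M\in[\frac12,2]$ such that
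\begin{equation}\label{I2}
\int\frac wu\,du=1,\qquad I_2:=\int\frac w{u^2}\,du\le-c_0,
\end{equation}
and, for $\operatorname{Im}z\ge0$,
\begin{equation}\label{Pen}
|1-\mathcal C[w](z)|\ge c_0\min\{1,|z|\},\qquad|k^2-\mathcal C[w](z)|\ge c_0k^2\quad(k\ge2).
\end{equation}
\end{lem}

\begin{proof}
Take a smooth bump $\vartheta_1\ge0$ that is positive exactly on $(-1,0)$, and let $m_*=-\mathcal C[\vartheta_1]$. Choose $z_1>0$ so small that $m_*(0)<2m_*(z_1)$. Put
\[
\vartheta(u)=\frac2{m_*(z_1)}\vartheta_1\Big(\frac{z_1(u+5)}5\Big),\qquad m(z)=\int\frac{\vartheta(u)}{z-u}\,du .
\]
Then $\vartheta>0$ exactly on an interval $(u_*,-5)$, $m(0)=2$ and $m(-5)<4$. We have $\operatorname{Im}m<0$ in the open upper half-plane and on $(u_*,-5)$. On $(-\infty,u_*]$, $m$ is negative. On $[-5,\infty)$, $m$ decreases strictly to zero, and $m'(0)<0$. Hence the only zero of $k^2+1-m(z)$ with $k\ge1$ and $\operatorname{Im}z\ge0$ is the simple zero $k=1$, $z=0$.

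For large $L$ let $\sigma'=-\vartheta+L^{-1}\varsigma_L(u/L)$. Here $\varsigma_L$ is bounded in $C_c^\infty((1,2))$ and is chosen so that $\int\sigma'=\int u\sigma'=0$. Then $\sigma'$ has a compactly supported primitive $\sigma$ with $\int\sigma=0$. By \eqref{w},
\[
k^2-\mathcal C[w](z)=k^2+Y(\gamma z)-Mm(z)+O(L^{-1}+\gamma),\qquad Y(z)=\int_0^\infty te^{-t^2/2+izt}dt,
\]
where the error is small in $C^1$, uniformly on the closed half-plane. Since $Y(0)=1$, the first condition in \eqref{I2} determines $M=1+O(L^{-1}+\gamma)$.

We have $|Y(z)|<1$ for $z\ne0$, and $Y\to0$ at infinity. So $|k^2+Y|\gtrsim k^2$ for all $k\ge1$. This gives \eqref{Pen} outside a fixed large disc, where $m$ is small. Inside the disc, $k^2-\mathcal C[w]$ is $C^1$-close to $k^2+1-m$, and it vanishes exactly at $z=0$ when $k=1$. The remaining claims follow on taking $L$ large and $\gamma_0$ small, because $I_2=\mathcal C[w]'(0)$.
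\end{proof}

Let $[-L_0,L_0]$ contain the supports of $\chi$ and $\sigma$. We say that a family of smooth functions $h(u)$ is bounded in $\cS^m$ if $h=0$ on $[-5,5]$ and, for each $j$, there are $C$ and $J$ independent of $\gamma,\nu$ such that
\begin{equation}\label{class}
|\pr_u^jh|\le C\la u\ra^{m-j}\big(\mathbf 1_{|u|\le L_0}+\gamma|u|\la\gamma u\ra^J\mu(\gamma u)\big).
\end{equation}
For functions of $(t,y,u)$ we require this of every $y$-derivative, uniformly in $(t,y)$. Differentiation and division by $u$ map $\cS^m$ to $\cS^{m-1}$. Bounded sets of $\cS^{-1}$ are bounded in $L^1$ and in every $H^j$, and $\cS^0\subset\gamma^{-1}\cS^{-1}$. By \eqref{w},
\begin{equation}\label{what}
w\in\cS^0,\qquad Z:=w/u\in\cS^{-1},\qquad\int\la\eta\ra^3(|\hat w|+|\hat Z|)\,d\eta\les1 .
\end{equation}

\subsection{The approximate solution}
\begin{lem}\label{lemapp}
On $[0,T]$ there are a speed $c(t)$ and a function $f^a$ such that, with $\ee^a=\ee[f^a]$,
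\begin{align}
&f^a-f_0-\al Z\cos y=O(\al^2)\ \text{ and }\ \pr_tf^a=O(\kappa)\ \text{ in }\cS^{-1},\label{app1}\\
&c=O(\al^2),\qquad\dot c=O(\kappa),\qquad P_0f^a(0)=f_0,\label{app2}\\
&\mathcal R:=\pr_tf^a+(u-c)\pr_yf^a+\ee^a\pr_uf^a-\kappa\beta^3\pr_u^2f^a=O(\nu^{12})\ \text{ in }\cS^0.\label{app3}
\end{align}
\end{lem}

\begin{proof}
Let $\tau=\kappa t/\al^2\in[0,1]$ and $\varkappa=\kappa/\al^4\in(0,1]$, so that $\beta=(1-\gamma^2\al^2\tau)^{-1}$. We look for $f=f^++\varkappa\al^2f^-$, with $f^+$ even and $f^-$ odd in $y$. Write $\mathcal V(f,g)=\ee[f]\pr_ug$. The odd part of \eqref{W}, and its even part divided by $\varkappa\al^2$, are
\begin{align*}
(u-c)\pr_yf^++\mathcal V(f^+,f^+)+\varkappa^2\al^4\big[\pr_\tau f^-+\mathcal V(f^-,f^-)-\al^2\beta^3\pr_u^2f^-\big]&=0,\\
(u-c)\pr_yf^-+\mathcal V(f^+,f^-)+\mathcal V(f^-,f^+)+\pr_\tau f^+-\al^2\beta^3\pr_u^2f^+&=0 .
\end{align*}
We treat $\varkappa$ and $\gamma$ as parameters and expand
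\[
f^+=f_0+\sum_{j\ge1}\al^jf_j^+,\qquad f^-=\sum_{j\ge1}\al^jf_j^-,\qquad c=\sum_{j\ge1}\al^jc_j(\tau).
\]
Each $f_j^\pm$ will be a polynomial in $\tau$ and a trigonometric polynomial in $y$, with coefficients in $\cS^{-1}$.

The linearized operator $\mathcal Lh=u\pr_yh+w\,\pr_y^{-1}P_{\ne}\int h\,du$ reverses parity in $y$. For $k\ne0$, the equation $(\mathcal Lh)_k=g_k\in\cS^0$ is equivalent, by \eqref{I2}, to
\[
h_k=\frac{g_k}{iku}+\frac Z{k^2}\int h_k\,du,\qquad\text{where}\quad(1-k^{-2})\int h_k\,du=\int\frac{g_k}{iku}\,du .
\]
So $\mathcal Lh=g$ has a solution in $\cS^{-1}$, of mean zero and of parity opposite to that of $g$, as soon as
\begin{equation}\label{solv}
P_0g=0,\qquad\int\frac{g_{\pm1}}u\,du=0 .
\end{equation}
The kernel of $\mathcal L$ contains $Z\cos y$ and all functions of $u$ alone.

Take $f_1^+=Z\cos y$ and $f_1^-=0$. At order $j\ge2$ the two equations read
\[
\mathcal Lf_j^+=-c_{j-1}Z\sin y+g_j^+,\qquad\mathcal Lf_j^-=g_j^--\pr_\tau f_j^+ .
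\]
The odd function $g_j^+\in\cS^0$ depends only on $f_i^\pm$ for $i<j$ and on $c_i$ for $i<j-1$. The even function $g_j^-\in\cS^0$ depends only on $f_i^\pm$ and $c_i$ for $i<j$. Its mean lies in $\cS^{-1}$, since the terms of $g_j^-$ that are merely in $\cS^0$ are products of $w$ with a field of mean zero.

For the first equation, \eqref{solv} is one real condition, and it determines $c_{j-1}$ because $I_2\ne0$. We solve this equation, and add to the solution a kernel element $h_j(\tau,u)+a_j(\tau)Z\cos y$ that vanishes at $\tau=0$. For the second equation, \eqref{solv} then prescribes $\pr_\tau h_j$ and $I_2\,\pr_\tau a_j$. We integrate in $\tau$ and solve for $f_j^-$. This completes the induction. As $g_2^+=-Z'\sin y\cos y$ contains only the modes $\pm2$, we have $c_1=0$.

Finally we truncate at an order $N$ with $N\delta\ge12$, which gives \eqref{app3}. Since $\pr_t=\kappa\al^{-2}\pr_\tau$ and the terms of order $\al$ do not depend on $\tau$, we obtain \eqref{app1} and \eqref{app2}.
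\end{proof}

\section{Stability estimates for the wave}\label{sec5}
\subsection{Angle-frequency coordinates}
Write $\ee^a=-\pr_y\phi$ with $P_0\phi=0$. By \eqref{I2} and \eqref{app1}, $\phi=\al\cos y+O(\al^2)$ and $\pr_t\phi=O(\kappa)$, with all $y$-derivatives. Let
\[
\mathcal T=(u-c)\pr_y+\ee^a\pr_u .
\]
For $|u|\ge\frac12$ and fixed $t$, put
\[
\bar u=\operatorname{sgn}(u)\sqrt{(u-c)^2+2\phi(y)},\qquad\omega(y,\bar u)=\big(1-2\phi(y)/\bar u^2\big)^{-1/2}.
\]
Then $\mathcal T\bar u=0$ and $u-c=\bar u/\omega$. With the mean $P_0\omega$ and the derivative taken at fixed $\bar u$, define
\[
p=\frac{\bar u}{P_0\omega},\qquad\pr_y\theta=\frac\omega{P_0\omega},\qquad\theta|_{y=0}=0 .
\]
Thus $\mathcal Tp=0$ and $\mathcal T\theta=p$. We extend the definition to all $u$ by multiplying $\theta-y$ and
\[
\Lambda:=p-(u-c)
\]
by a cutoff that vanishes for $|u|\le\frac12$ and equals one for $|u|\ge\frac34$. This gives a diffeomorphism $(y,u)\mapsto(\theta,p)$ of $\T\times\R$. Let $dy\,du=\mathcal J\,d\theta\,dp$. On $|p|\ge1$ we have $\mathcal T=p\pr_\theta$, and there $\mathcal J$ is independent of $\theta$ because $\mathcal T$ is divergence free.

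We write $h=O_m(\varepsilon)$ if $|\pr_\theta^i\pr_p^jh|\le C_{ij}\varepsilon\la p\ra^{-m-j}$ for all $i,j$. The meaning is the same in the variables $(y,u)$. Fix a smooth function $\ell(p)$ equal to $1/p$ for $|p|\ge1$. Taylor expansion of the definitions gives
\begin{equation}\label{coord}
\begin{gathered}
\theta-y=O_2(\al),\qquad\mathcal J-1=O_2(\al),\qquad\Lambda=O_1(\al),\\
\pr_t\theta=O_2(\kappa),\qquad\pr_t\Lambda=O_1(\kappa),\qquad\Lambda=\al\,\ell(p)\cos\theta+O_1(\al^2)\ \text{ on }|p|\ge1 .
\end{gathered}
\end{equation}
Here the time derivatives are taken at fixed $(y,u)$. Put
\[
V=\beta^{3/2}\pr_u=a_1\pr_p+a_2\pr_\theta,\qquad W=\kappa^{-1}\big(\pr_tp\,\pr_p+\pr_t\theta\,\pr_\theta\big).
\]
Then $a_1-1$ and $a_2$ are $O_0(\al)$, and the coefficients of $W$ are $O_0(1)$. On $|p|\ge1$ the operator $\pr_t+\mathcal T-\kappa\beta^3\pr_u^2$ becomes
\[
\mathcal P=\pr_t+p\pr_\theta-\kappa V^2+\kappa W .
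\]

\subsection{A smoothing estimate}
Fix $T'\le T$. Time norms are now taken on $[0,T']$, and $\hat R_k(t,\eta)$ is the Fourier transform in $(\theta,p)$. Define the dual pair of seminorms
\[
\|S\|_{\cZ}^2=\sum_{k\ne0}\Big(\int\|\hat S_k(\cdot,\eta)\|_{L^2_t}d\eta\Big)^2,\qquad\|R\|_{\cZ'}^2=\sum_{k\ne0}\sup_\eta\|\hat R_k(\cdot,\eta)\|_{L^2_t}^2 .
\]
Since $\la\eta\ra^{-1}\in L^2$,
\begin{equation}\label{emb}
\|S\|_\cZ\les\|S\|_{L^2_{t,\theta}H^1_p},\qquad\|P_{\ne}R\|_{L^2_{t,\theta}H^{-1}_p}\les\|R\|_{\cZ'} .
\end{equation}

\begin{lem}\label{lemK}
Let $R$ be smooth and let $\mathcal PR=S_1+S_2+VG$, with $P_0S_1=0$. Then
\[
\|R\|_{\cZ'}\les\|R(0)\|_{L^2}+\|S_1\|_\cZ+\|S_2\|_{L^1L^2}+\kappa^{-1/2}\|G\|_{L^2L^2}.
\]
\end{lem}

\begin{proof}
Call the right side $\mathsf D$, and let $\mathsf E=\|R\|_{L^\infty L^2}+\kappa^{1/2}\|VR\|_{L^2L^2}$. The operators $V+V^*$ and $W+W^*$ are multiplications by bounded functions, and $\kappa T\le1$. So the $L^2$ energy estimate gives
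\begin{equation}\label{K1}
\mathsf E^2\les\mathsf D^2+\mathsf D\|R\|_{\cZ'} .
\end{equation}

Choose any real numbers $\eta_k$ and any smooth nondecreasing $\varphi:\R\to[0,1]$. Let $\mathcal M$ be the Fourier multiplier with symbol $k^{-1}\varphi(\eta-\eta_k)$ for $k\ne0$, and zero for $k=0$. Both $\mathcal M$ and $\pr_\theta\mathcal M$ have norm at most one on $L^2$. Since
\[
\pr_pR=a_1^{-1}VR-\pr_\theta(a_1^{-1}a_2R)+R\,\pr_\theta(a_1^{-1}a_2),
\]
and $\mathcal M$ commutes with $\pr_p$ and $\pr_\theta$, we get
\begin{equation}\label{K2}
\|\mathcal MR\|_{L^2}+\|\nb_{\theta,p}\mathcal MR\|_{L^2}\les\|VR\|_{L^2}+\|R\|_{L^2}.
\end{equation}
On the Fourier side $p\pr_\theta$ is $-k\pr_\eta$. Therefore
\[
\frac d{dt}\la\mathcal MR,R\ra+\frac1{2\pi}\sum_{k\ne0}\int\varphi'(\eta-\eta_k)|\hat R_k|^2d\eta
=2\operatorname{Re}\la\kappa V^2R-\kappa WR+S_1+S_2+VG,\mathcal MR\ra .
\]
We integrate in time, move one $V$ or $W$ onto $\mathcal MR$, and use \eqref{K2} and $\|\mathcal MR\|_{\cZ'}\le\|R\|_{\cZ'}$. The resulting bound does not depend on $\varphi$ or $\eta_k$. Let $\varphi'$ tend to the Dirac mass, and take the supremum over the $\eta_k$. This gives
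\[
\|R\|_{\cZ'}^2\les\mathsf E^2+\mathsf D\mathsf E+\mathsf D\|R\|_{\cZ'} .
\]
Together with \eqref{K1}, this proves the lemma.
\end{proof}

\subsection{The linearized equation}
The next proposition is the main step. The second term of $S$ below is the modulation of the phase.

\begin{prop}\label{propL}
Let $r$ be smooth and real, let $\rho=P_{\ne}\int r\,du$, and let $\rho_k$ be its Fourier coefficients in $y$. Suppose that on $[0,T']$
\begin{equation}\label{eqr}
\pr_tr+\mathcal Tr-\kappa\beta^3\pr_u^2r=S+\mathcal N,\qquad S=-\ee[r]\pr_uf^a-2\al^{-1}(\operatorname{Im}\rho_1)\pr_yf^a .
\end{equation}
Put $\sY=\|\rho\|_{L^2H^{-1/2}}$ and $\sn=\|r(0)\|_{L^2}+\|\mathcal N\|_{L^1L^2}$. Then $\sY\les\nu^{-2}\sn$.
\end{prop}

\begin{proof}
Let $\sz=\al^{1/2}\sY+\nu^{-2}\sn$. It suffices to prove $\sY\les\sz$, since $\al$ is small. We use repeatedly that $\al^{1/2}(\sY+\sz)\les\sz$ and $\kappa T=\al^2$.

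\smallskip\noindent\emph{Step 1: the plateau.}
The source $S$ is supported in $|p|\ge4$, and $\|S\|_{L^1L^2}\les\nu^{-1}\sY$. Take a smooth $\psi_0(p)\in[0,1]$ equal to $1$ for $|p|\le2$ and to $0$ for $|p|\ge4$, and let $\Omega=e^{\psi_0/\al}$. Then $\mathcal T\Omega=0$ everywhere, $|\pr_t\Omega|\les\kappa\al^{-1}\Omega$ and $|\pr_u\Omega|\les\al^{-1}\Omega$. The energy estimate for \eqref{eqr} gives
\[
\frac d{dt}\|\Omega r\|_{L^2}\les\kappa\al^{-2}\|\Omega r\|_{L^2}+\|S\|_{L^2}+e^{1/\al}\|\mathcal N\|_{L^2}.
\]
Since $\kappa\al^{-2}T=1$ and $e^{-1/\al}\les\nu^4$, we conclude that
\begin{equation}\label{plat}
\sn+\|r\|_{L^\infty L^2(|p|\le2)}\les\sn+\nu^3\sY\les\nu^2\sz .
\end{equation}
Let $R=\zeta(p)r$, where the cutoff $\zeta$ vanishes for $|p|\le1$ and equals one for $|p|\ge2$. Then
\begin{equation}\label{eqR}
\mathcal PR=S+\zeta\mathcal N-2\kappa V(rV\zeta)+\kappa(V^2\zeta+W\zeta)r,
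\end{equation}
and the last two terms involve $r$ only on $|p|\le2$.

\smallskip\noindent\emph{Step 2: the source.}
Define
\[
S^0=-(\pr^{-1}\rho)(\theta)\,w(p)+2(\operatorname{Im}\rho_1)Z(p)\sin\theta .
\]
By \eqref{app1} and \eqref{coord}, $\pr_uf^a=w(p)+O_1(\al)$ and $\pr_yf^a=-\al Z(p)\sin\theta+O_1(\al^2)$. We apply Lemma \ref{lemcomp} to the first term of $S$, using \eqref{what} for the factor $\beta^2-1$, and \eqref{emb} to the second. This gives
\begin{equation}\label{S1}
\|S-S^0\|_\cZ\les\al^{1/2}\sY .
\end{equation}

The $\theta$-mean of $S$ is much smaller. Write $\ee[r]=-\pr_y\psi$ with $\psi$ of mean zero, and let $d=2\al^{-1}\operatorname{Im}\rho_1$ and $\Psi=\psi(y)+d\,(u-c)$. Then $S$ is a Poisson bracket:
\[
S=\pr_y\Psi\,\pr_uf^a-\pr_u\Psi\,\pr_yf^a=\mathcal J^{-1}\big(\pr_\theta\Psi\,\pr_pf^a-\pr_p\Psi\,\pr_\theta f^a\big).
\]
As $u-c=p-\Lambda$, and $\mathcal J$ is independent of $\theta$ on the support of $S$,
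\[
P_0S=-\mathcal J^{-1}\pr_pP_0\big((\psi-d\Lambda)\pr_\theta f^a\big).
\]
By \eqref{app1} and \eqref{app3}, $p\,\pr_\theta f^a=\mathcal R-\pr_tf^a+\kappa\beta^3\pr_u^2f^a=O_1(\kappa)$. Moreover $d\Lambda=O_1(|\rho_1|)$ and $\pr_p\psi=-\ee[r]\,\pr_py$. Hence
\begin{equation}\label{S2}
|P_0S|\les\kappa\la p\ra^{-3}\|\rho(t)\|_{H^{-1/2}} .
\end{equation}

\smallskip\noindent\emph{Step 3: the nonzero modes.}
Let $R^{\rm K}$ and $R^{\rm f}$ solve, with zero initial data,
\[
(\pr_t+p\pr_\theta-\kappa\pr_p^2)R^{\rm K}=S^0,\qquad(\pr_t+p\pr_\theta)R^{\rm f}=S^0 .
\]
They are given by \eqref{Duh}, with $\nu_*$ replaced by $\kappa$ and by $0$. Minkowski's inequality and \eqref{what} give
\[
\sup_\eta\|\hat R^{\rm K}_k\|_{L^2_t}\le|k|^{-1}\int\|\hat S_k^0\|_{L^2_t}d\eta\les|k|^{-2}\|\rho_k\|_{L^2_t}.
\]
The energy identity then yields $\|R_k^{\rm K}\|_{L^\infty L^2}^2+\kappa\|\pr_pR_k^{\rm K}\|_{L^2L^2}^2\les|k|^{-3}\|\rho_k\|_{L^2_t}^2$. Summing in $k$,
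\begin{equation}\label{RK}
\|R^{\rm K}\|_{\cZ'}+\kappa^{1/2}\big\|\big(\pr_\theta R^{\rm K},\,\pr_pR^{\rm K},\,\pr_\theta\pr_pR^{\rm K}\big)\big\|_{L^2L^2}\les\sY .
\end{equation}
Also $1-\Gamma(s,\eta)\les\kappa\la\eta\ra^3\la\eta+ks\ra^3$, so by \eqref{what}
\begin{equation}\label{Rf}
\|\hat R_k^{\rm K}(\cdot,\eta)-\hat R^{\rm f}_k(\cdot,\eta)\|_{L^2_t}\les\kappa\la\eta\ra^3\|\rho_k\|_{L^2_t}.
\end{equation}

The difference $R-R^{\rm K}$ solves \eqref{eqR} with $S$ replaced by
\[
S-S^0+\kappa(V^2-\pr_p^2)R^{\rm K}-\kappa WR^{\rm K}.
\]
We have $V^2-\pr_p^2=V(V-\pr_p)+(V-\pr_p)\pr_p$ and $V-\pr_p=(1-a_1^{-1})V+a_1^{-1}a_2\pr_\theta$. So the last two terms have the form $VG+S_2$, with
\[
|G|\les\kappa\al|\nb_{\theta,p}R^{\rm K}|,\qquad|S_2|\les\kappa\big(|\nb_{\theta,p}R^{\rm K}|+|\pr_\theta\pr_pR^{\rm K}|\big).
\]
By \eqref{RK}, $\kappa^{-1/2}\|G\|_{L^2L^2}+\|S_2\|_{L^1L^2}\les\al\sY$. By \eqref{S2}, $\|P_0S\|_{L^1L^2}\les\kappa T^{1/2}\sY\le\al\sY$. Lemma \ref{lemK}, \eqref{plat} and \eqref{S1} now give
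\begin{equation}\label{Rne}
\|R-R^{\rm K}\|_{\cZ'}\les\sz,\qquad\|R\|_{\cZ'}\les\sY+\sz .
\end{equation}

\smallskip\noindent\emph{Step 4: the zero mode.}
Let $R_0=P_0R$. The mean of \eqref{eqR} is
\[
\pr_tR_0-\kappa\pr_p^2R_0=\kappa P_0\big[\pr_p^2(b_2R)+\pr_p(b_1R)+b_0R\big]+\Sigma_0,
\]
where $b_2=a_1^2-1=O_0(\al)$ and $b_1,b_0=O_0(1)$. By \eqref{plat} and \eqref{S2},
\[
\|\Sigma_0\|_{L^1H^{-2}}\les\kappa T^{1/2}\sY+\nu^2\sz .
\]
The energy estimate in $H^{-2}_p$ reads
\begin{align*}
\frac12\frac d{dt}\|R_0\|_{H^{-2}}^2+\kappa\|R_0\|_{H^{-1}}^2
&\le\kappa\|R_0\|_{H^{-2}}^2+\|\Sigma_0\|_{H^{-2}}\|R_0\|_{H^{-2}}\\
&\quad+C\kappa\big(\al\|R_0\|_{H^{-1}}+\|R_0\|_{H^{-2}}\big)\|R\|_{L^2_\theta H^{-1}_p}.
\end{align*}
We absorb the terms $\|R_0\|_{H^{-1}}$ on the left, and use Gronwall's inequality, \eqref{emb} and \eqref{Rne}. This gives $\|R_0\|_{L^\infty H^{-2}}\les\kappa^{1/2}(\sY+\sz)+\nu^2\sz$. Multiplying by $T^{1/2}$,
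\begin{equation}\label{R0}
\|R_0\|_{L^2H^{-2}}\les\al(\sY+\sz)+\nu\sz\les\sz .
\end{equation}
Together with \eqref{plat} and \eqref{Rne}, this bounds all smooth moments:
\begin{equation}\label{mom}
\Big\|\iint m\,r\,d\theta\,dp\Big\|_{L^2_t}+\Big\|\iint m\,R\,d\theta\,dp\Big\|_{L^2_t}\les\sY+\sz\qquad\text{if }m=O_1(1).
\end{equation}

\smallskip\noindent\emph{Step 5: the density.}
Let $\varphi$ have mean zero and norm one in $L^2H^{1/2}(\T)$. Then
\[
\int\rho\varphi\,dy=\iint r\,\big(\varphi(\theta)+\tilde\varphi\big)\,d\theta\,dp,\qquad\tilde\varphi=\varphi(y)\mathcal J-\varphi(\theta).
\]
After integration in time, replacing $r$ by $R$ costs $O(\sz)$, by \eqref{plat}. Lemma \ref{lemcomp} gives $\|\tilde\varphi\|_\cZ\les\al^{1/2}$. Changing variables from $\theta$ to $y$ at fixed $p$, we find
\[
P_0\tilde\varphi=\int\varphi(y)\big(\mathcal J\,\pr_y\theta|_p-1\big)dy,
\]
which is bounded in $L^2H^2_p$. So the pairing of $R$ with $\tilde\varphi$ is $O(\sz)$, by \eqref{Rne} and \eqref{R0}. In the pairing with $\varphi(\theta)$ we may replace $R$ by $R^{\rm f}$ at a cost $O(\sz)$, by \eqref{Rne} and \eqref{Rf}. By duality,
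\begin{equation}\label{Volt}
\rho_k(t)=\int R_k^{\rm f}\,dp+\varepsilon_k(t),\qquad\sum_{k\ne0}|k|^{-1}\|\varepsilon_k\|_{L^2_t}^2\les\sz^2 .
\end{equation}

\smallskip\noindent\emph{Step 6: the Volterra equations.}
We use the Laplace variable $\lm$ to denote causal convolution operators. For $k\ge2$, \eqref{Volt} reads
\[
\big(1-k^{-2}\mathcal C[w](i\lm/k)\big)\rho_k=\varepsilon_k .
\]
Since $\rho$ is real, \eqref{Pen} gives
\begin{equation}\label{high}
\sum_{|k|\ge2}|k|^{-1}\|\rho_k\|_{L^2_t}^2\les\sz^2 .
\end{equation}

For $k=1$, let $B=i\operatorname{Im}\rho_1$, so that $R_1^{\rm f}=(\lm+ip)^{-1}(i\rho_1w-BZ)$. The functions
\[
m_j(\lm)=\int\frac{w(p)\,dp}{p^j(\lm+ip)},\qquad j=0,1,2,
\]
are bounded on $\operatorname{Re}\lm>0$, because the Fourier transforms of $w/p^j$ are bounded in $L^1$. By \eqref{I2},
\[
\lm m_1=1-im_0=1-\mathcal C[w](i\lm),\qquad\lm m_2=I_2-im_1 .
\]
Hence $(1+\lm)m_2$ is bounded, and $|(1+\lm)m_1|\ge c_0$ by \eqref{Pen}. Put
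\[
U=(1+\lm)^{-1}(\lm\rho_1+B)=\rho_1-(1+\lm)^{-1}\operatorname{Re}\rho_1 .
\]
Equation \eqref{Volt} for $k=1$ is $\rho_1=im_0\rho_1-m_1B+\varepsilon_1$, that is, $(1+\lm)m_1U=\varepsilon_1$. The operator $(1+\lm)^{-1}$ preserves real functions, so $\operatorname{Im}U=\operatorname{Im}\rho_1$. Thus
\begin{equation}\label{Im}
\|\operatorname{Im}\rho_1\|_{L^2_t}\le\|U\|_{L^2_t}\les\sz .
\end{equation}
Moreover, as $\ell=1/p$ on the support of $w$,
\[
\int\ell R_1^{\rm f}\,dp=im_1\rho_1-m_2B=I_2\rho_1-(1+\lm)m_2U .
\]
We have $\int\la\eta\ra^3|\hat\ell|\,d\eta<\infty$. So \eqref{Rf} and \eqref{Rne} allow us to replace $R^{\rm f}$ by $R$:
\begin{equation}\label{A}
\Big\|\int\ell R_1\,dp-I_2\rho_1\Big\|_{L^2_t}\les\sz .
\end{equation}

\smallskip\noindent\emph{Step 7: the momentum.}
It remains to bound $\operatorname{Re}\rho_1$. Let $Q(t)=\iint\Lambda r\,dy\,du$. By \eqref{eqr},
\[
\dot Q=\iint\big(\pr_t\Lambda+\kappa\beta^3\pr_u^2\Lambda+\mathcal T\Lambda\big)r+\iint\Lambda S+\iint\Lambda\mathcal N,
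\]
where the integrals are in $dy\,du$. We have $\mathcal T\Lambda=\mathcal Tp-\ee^a$ and $\iint\Lambda S=\iint pS-\iint\ee[r]f^a$. The two force terms cancel by the Poisson equation:
\[
\iint\ee^ar+\iint\ee[r]f^a=\beta^{-2}\int\pr_y\big(\ee^a\,\ee[r]\big)dy=0 .
\]
We estimate the other terms as follows.
\begin{itemize}
\item The coefficient $\pr_t\Lambda+\kappa\beta^3\pr_u^2\Lambda$ is $O_1(\kappa)$, so \eqref{mom} applies.
\item The function $\mathcal Tp$ is bounded and supported in $|p|\le1$, so \eqref{plat} applies.
\item We have $\iint pS=\int p\,\mathcal J\,P_0S\,dp$, which is bounded by \eqref{S2}.
\item Finally, $|Q(0)|+\|\iint\Lambda\mathcal N\|_{L^1_t}\les\sn$.
\end{itemize}
Integrating in time, and using $T^{3/2}\nu^2\le\al$, we get
\[
\|Q\|_{L^2_t}\les\kappa T(\sY+\sz)+T^{3/2}\nu^2\sz\les\al\sz .
\]
On the other hand, \eqref{coord}, \eqref{plat} and \eqref{mom} give
\[
\Big\|Q-\al\operatorname{Re}\int\ell R_1\,dp\Big\|_{L^2_t}\les\al^2(\sY+\sz)+T^{1/2}\nu^2\sz\les\al\sz .
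\]
Since $I_2$ is real and $|I_2|\ge c_0$, \eqref{A} yields $\|\operatorname{Re}\rho_1\|_{L^2_t}\les\sz$. With \eqref{high} and \eqref{Im}, this is $\sY\les\sz$.
\end{proof}

\subsection{Nonlinear estimates and the proof of Theorem \ref{thm2}}\mbox{}

\emph{Step (I): the initial datum.} Let $F^0(v)=\gamma f_0(v/\gamma)$ and
\[
F_{\rm in}(x,v)=F^0(v)+\gamma\,\chi\Big(\frac v{\log(1/\nu)}\Big)(f^a-f_0)\Big(0,x,\frac v\gamma\Big).
\]
It has unit mass by \eqref{app2}. We have $F^0-\mu=\gamma\tilde\sigma_\gamma(v/\gamma)$, with $\tilde\sigma_\gamma$ bounded in $C_c^\infty$ independently of $\delta$. By \eqref{app1} and \eqref{class}, the second term of $F_{\rm in}$ is $O(\al\gamma)$ on $|v|\le L_0\gamma$. Elsewhere it is $O(\al\gamma^2\la v\ra^J\mu)$, and it is supported in $|v|\les\log(1/\nu)$. So $F_{\rm in}\ge\mu/2$ if $\gamma_0$ and $\nu_0$ are small.

The same bounds and $h\log h-h+1\le(h-1)^2$ give $\mathcal F(F_{\rm in})\les\gamma^3$. The Sobolev bound in \eqref{size} follows from \eqref{class} for $s=0$ and $s=2$, and then by interpolation.

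Now take $F_{\rm in}$, or any smooth nonnegative datum within $\nu^{11}$ of it in $L^1\cap L^2$. In one dimension the field is bounded by the mass, and the smooth solution is global. Define $f$ by \eqref{scale}, with the speed $c$ of Lemma \ref{lemapp}, and let $g=f-f^a$. The cutoff error is $O(\nu^j)$ for every $j$, and $\gamma^{-2}\le\nu^{-1}$. Hence
\begin{equation}\label{small}
\|g(0)\|_{L^1\cap L^2}+\|\mathcal R\|_{L^1(0,T;L^1\cap L^2)}+\|\pr_y\mathcal R\|_{L^1(0,T;L^2)}\les\nu^{10}.
\end{equation}

\emph{Step (II): the bootstrap.} The function $g$ solves
\begin{equation}\label{eqg}
\pr_tg+\mathcal Tg+\ee[g]\pr_ug-\kappa\beta^3\pr_u^2g=-\ee[g]\pr_uf^a-\mathcal R .
\end{equation}
Write $g=a(t)\pr_yf^a+r$, where $a$ solves the linear ordinary differential equation
\[
\dot a=2\al^{-1}\operatorname{Im}\int\big(g-a\,\pr_yf^a\big)_1\,du,\qquad a(0)=0 .
\]
Differentiating \eqref{app3} in $y$, we see that $r$ solves \eqref{eqr} with
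\[
\mathcal N=-\mathcal R-a\,\pr_y\mathcal R-\ee[g]\pr_ug .
\]
Let $\sY=\sY(T')$ be as in Proposition \ref{propL}. Then $\|a\|_{L^\infty}\les\al^{-1}T^{1/2}\sY\le\nu^{-1/2}\sY$, and so $\|\ee[g]\|_{L^2L^2}\les\nu^{-1}\sY$.

The transport field in \eqref{eqg} is divergence free, and $\pr_uf^a$ is $O(\gamma^{-1})$ in $L^\infty_y(L^1_u\cap L^2_u)$. The $L^1$ and $L^2$ estimates for \eqref{eqg} and \eqref{small} give
\begin{equation}\label{g}
\|g\|_{L^\infty(L^1\cap L^2)}+\kappa^{1/2}\|\pr_ug\|_{L^2L^2}\les\nu^{10}+\nu^{-2}\sY .
\end{equation}
Since $\|\ee[g]\|_{L^\infty_y}\les\|g\|_{L^1}$ and $(T/\kappa)^{1/2}\le\nu^{-1}$,
\[
\sn\les\nu^{10}+\nu^9\sY+\nu^{-1}(\nu^{10}+\nu^{-2}\sY)^2 .
\]
Proposition \ref{propL} then gives
\[
\sY\les\nu^8+\nu^7\sY+\nu^{-7}\sY^2 .
\]
The function $\sY(T')$ is continuous and vanishes at $T'=0$. As long as $\sY\le\nu^{15/2}$, the last inequality improves this to $\sY\les\nu^8$. Therefore $\sY(T)\les\nu^8$, and by \eqref{g}
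\begin{equation}\label{final}
\sup_{0\le t\le T}\|f(t)-f^a(t)\|_{L^1\cap L^2}\les\nu^6 .
\end{equation}

\emph{Step (III): the lower bounds.} By \eqref{app1} and \eqref{final}, $\ee[f]=\al\sin y+O(\al^2)$ uniformly. With \eqref{scale} and $\xi=\int_0^sc$, this is the first bound in \eqref{wave}.

For the second bound we work in the region $|u|\le L_0$. There
\[
F=\gamma\beta f_0+\gamma\al Z\cos y+O(\gamma\al^2)+\gamma\beta g,
\]
and $h_0=\gamma\beta f_0/\mu\in[\frac12,2]$. The map $F\mapsto q$ in \eqref{defq} is $4$-Lipschitz on $F\ge0$, with derivative $b'(h)=4(1+h)^{-2}$. Hence
\[
q=\mu\,b(h_0)+b'(h_0)\gamma\al Z\cos y+O(\gamma\al^2+\gamma|g|).
\]
The first term is independent of $x$, and $b'(h_0)\ge\frac49$. By \eqref{w}, $\|Z\|_{L^2(|u|\le L_0)}\gtrsim1$. Since $dv=\gamma\beta^{-1}du$, the first Fourier coefficient of $q$ satisfies $\|q_1\|_{L^2_v}\gtrsim\al\gamma^{3/2}$. This completes the proof of Theorem \ref{thm2}. \qed

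\begin{proof}[Proof of Corollary \ref{coro}]
The upper bounds are \eqref{LD} and \eqref{ED}. For the lower bounds, fix $0<\delta<(1-2a)/4$ and take $\gamma=c_\delta\eps^{2/3}$, with $c_\delta$ so small that $\gamma\le\gamma_0$ and $\mathcal F(F_{\rm in})\le\eps^2$. Theorem \ref{thm2} applies for small $\nu$. By \eqref{wave}, the integrals of $\|E\|_{L^1}^2$ and $\|P_{\ne}q\|_{H^{-2}_xL^2_v}^2$ are at least constant multiples of $\nu^{4\delta-1}\gamma^6$ and $\nu^{4\delta-1}\gamma^5$, respectively. Since $\gamma^6\approx\eps^4$, $\gamma^5\approx\eps^{10/3}$ and $\delta$ is arbitrarily small, the corollary follows.
\end{proof}

\appendix
\section{A composition estimate}
We use the coordinates and seminorms of Section \ref{sec5}.

\begin{lem}\label{lemcomp}
Let $m_0=O_0(1)$ be independent of $\theta$, and let $m-m_0=O_1(\al)$. For $\varphi\in L^2_tH^{1/2}(\T)$, the function $\Phi=\varphi(y(\theta,p))\,m-\varphi(\theta)\,m_0$ satisfies
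\[
\|\Phi\|_\cZ\les\al^{1/2}\|\varphi\|_{L^2H^{1/2}} .
\]
\end{lem}

\begin{proof}
For fixed $(t,p)$ and $s\in[0,1]$, the maps $\theta\mapsto\theta+s(y-\theta)$ are diffeomorphisms of $\T$, uniformly close to the identity in each $C^j$. Composition with them is uniformly bounded on $H^{\pm1/2}$. We have
\begin{align*}
\varphi(y)-\varphi(\theta)&=(y-\theta)\int_0^1\varphi'(\theta+s(y-\theta))\,ds,\\
\pr_p\Phi&=\varphi'(y)\,m\,\pr_py+\varphi(y)\,\pr_p(m-m_0)+(\varphi(y)-\varphi(\theta))\,\pr_pm_0 .
\end{align*}
So \eqref{coord} gives, at each $(t,p)$,
\[
\|\Phi\|_{H^{1/2}_\theta}\les\|\varphi\|_{H^{1/2}},\qquad
\la p\ra\|\Phi\|_{H^{-1/2}_\theta}+\la p\ra^2\|\pr_p\Phi\|_{H^{-1/2}_\theta}\les\al\|\varphi\|_{H^{1/2}} .
\]
Decompose $\Phi=\sum_P\Phi^P$ by a smooth dyadic partition of unity, with $\la p\ra\approx P\ge1$ on the support of $\Phi^P$. For a function $h(p)$ with values in a Hilbert space, Cauchy-Schwarz and Plancherel give $\|\hat h\|_{L^1}^2\les\|h\|_{L^2}\|h'\|_{L^2}$. We apply this to each mode, with values in $L^2_t$, and sum in $k$ by Cauchy-Schwarz:
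\[
\|\Phi^P\|_\cZ^2\les\|\Phi^P\|_{L^2_{t,p}H^{1/2}_\theta}\|\pr_p\Phi^P\|_{L^2_{t,p}H^{-1/2}_\theta}\les P^{1/2}\cdot\al P^{-3/2}\,\|\varphi\|_{L^2H^{1/2}}^2 .
\]
Taking square roots and summing over dyadic $P$ proves the lemma.
\end{proof}

\end{document}
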